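\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1.15in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\I}{{\rm i}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\nm}{\mathsf{n}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\lambda}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Fragmentation of a condensate in the attractive delta Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

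\begin{abstract}
We determine how a one-dimensional condensate of positive density breaks up into bound states under an attractive contact interaction. The sizes and velocities of the fragments obey a law of large numbers with explicit rational densities. For flat initial data these are the densities predicted by Piroli, Calabrese and Essler.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the one-dimensional Bose gas with an attractive delta interaction, started from a \emph{condensate}: all $N$ particles are put in the same one-particle state, spread over an interval whose length $L$ is proportional to $N$. The gas has a bound state of $n$ particles for every $n$ \cite{McG}, with energy of order $-n^3$, so it has no thermal equilibrium at positive density. On the line the condensate breaks into bound fragments, which then fly apart. One would like to know how many fragments of each size are produced, and at which velocities. The classical version of this question is the description of the modulational instability of the focusing nonlinear Schr\"odinger equation as a gas of solitons \cite{GAZ}. The quantum bound states, known as \emph{strings}, have recently been observed in cold atomic gases \cite{Hor}.

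The physics literature approaches such problems through the quench action of Caux and Essler \cite{CE}, a saddle point evaluation of the sum over eigenstates. De Nardis, Wouters, Brockmann and Caux \cite{DWBC} used it to treat the flat condensate in the repulsive gas, starting from an overlap formula proved in \cite{Bro}. The attractive case was taken up by Piroli, Calabrese and Essler \cite{PCE1,PCE2}, who found that strings of every size appear with positive density and predicted these densities exactly. Their computation is carried out on a ring. Besides the saddle point approximation, it rests on the string hypothesis, an unproved description of the complex solutions of the Bethe equations. Exact dynamics have been computed numerically for a few particles \cite{Zil}. As far as we know, there was no rigorous result on the string densities in the regime where $N$ is proportional to $L$.

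We prove the prediction on the whole line, where strings are exact and are the outgoing channels of the scattering problem. The result also goes beyond the flat case. It covers condensates with an arbitrary macroscopic profile of density and velocity, it holds up to exponentially small probabilities, and it gives closed formulas for all string sizes. For instance, a flat condensate of density $\varrho$ produces asymptotically
\[
N\big/\sqrt{1+8\varrho/c}
\]
fragments, where $c$ is the strength of the attraction.

The computation has a parallel in the study of flat initial data for the KPZ equation and the exclusion process. Le Doussal and Calabrese \cite{LC}, and rigorously Ortmann, Quastel and Remenik \cite{OQR}, pass from half-flat to flat data and find that the surviving residues arrange the strings in \emph{pairs} of equal size and opposite velocity. On such pairs the complicated cross factors cancel. (The relation with the quench problem is discussed in \cite{CL}.) These residue sums are written at fixed $N$, and we do not know how to control them when $N$ is proportional to $L$. A similar pairing appears here in a different form. The two members of a pair cancel in suitable products of our observables, and the cancellation corresponds to an identity between finite matrices. This identity is what makes the problem explicitly solvable at every density.

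Several ingredients have a history. Our observables are the scattering amplitudes of the Dicke model, diagonalized by Rupasov and Yudson \cite{RY}, whose relation with photon bound states is studied in \cite{MCC}. Recovering string densities from such amplitudes is the string-charge duality of \cite{IQDB}. The stationary state in Section \ref{sec:pair} is known in quantum optics \cite{LPH}, and reflection identities of the kind we use appear in \cite{SRZ,PPV}. We prove what we need of all this. The only substantial result we quote is the Plancherel theorem for the attractive gas.

\medskip
\noindent{\bf Outline.} Section \ref{sec:main} states the results. In Section \ref{sec:gen} we reduce a generating function of the fragments to a linear matrix equation. Section \ref{sec:pair} uses a reflection identity to solve this equation in the flat case. Section \ref{sec:lln} deduces the law of large numbers. Appendix \ref{app:weak} treats the weak coupling limit, and Appendix \ref{app:tof} verifies that strings describe the gas at large times.

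\section{Main results}\label{sec:main}

\subsection{Preliminaries}

The Hamiltonian is
\[
H_N=-\sum_{j=1}^N\partial_{x_j}^2-2\sum_{i<j}\delta(x_i-x_j),
\]
acting on symmetric functions, which we regard as elements of $L^2(W_N)$ with $W_N=\{x\in\rr^N:x_1<\dots<x_N\}$. The case of an interaction $-2c\,\delta$ follows by rescaling space, which replaces a density $\varrho$ by $\varrho/c$. For distinct $\la_1,\dots,\la_N\in\cc$ the \emph{Bethe function} is
\begin{equation}\label{eq:bethe}
\psi_\la(x)=\sum_{\pi\in S_N}\prod_{i<j}\frac{\la_{\pi(i)}-\la_{\pi(j)}-\I}{\la_{\pi(i)}-\la_{\pi(j)}}\;e^{\I\sum_j\la_{\pi(j)}x_j},\qquad x\in W_N.
\end{equation}

A \emph{string configuration} is an unordered collection of pairs $(n_a,k_a)\in\zz_{\ge1}\times\rr$, with distinct $k_a$ and $\sum_an_a=N$. We identify it with the set $\la$ of the $N$ numbers $k_a+\I(j-\frac{n_a+1}2)$, $1\le j\le n_a$. For such $\la$, the only permutations which contribute to \eqref{eq:bethe} list each string in order of increasing imaginary part. The corresponding exponential is
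\begin{equation}\label{eq:cluster}
\prod_ae^{\I n_ak_aX_a-\frac12\sum|x_i-x_j|},
\end{equation}
where $X_a$ is the centre of mass of the particles assigned to string $a$, and the sum runs over pairs of these particles. In particular $\psi_\la$ is bounded. Moreover $\overline{\psi_\la}=\psi_{-\la}$.

Let $\mu_N$ be the measure on string configurations given by
\[
\int\Phi\,d\mu_N=\sum_{\ell}\frac1{\ell!}\sum_{n_1+\dots+n_\ell=N}\int_{\rr^\ell}\frac{d\vec k}{(2\pi)^\ell}\,\Phi\,\det\!\left[\frac1{\frac12(n_a+n_b)+\I(k_a-k_b)}\right]_{a,b=1}^\ell .
\]
The Plancherel theorem of Oxford \cite{Oxf} and Heckman and Opdam \cite{HO} (see also \cite{BCPS}) reads as follows.

\begin{thm}\label{thm:planch}
The transform $\wh F(\la)=\int_{W_N}\psi_{-\la}(x)F(x)\,dx$, defined for $F\in L^1\cap L^2$, extends to an isometry from $L^2(W_N)$ into $L^2(\mu_N)$. It turns $e^{-\I tH_N}$ into multiplication by $e^{-\I tE}$, where $E=\sum_a\big(n_ak_a^2-\frac1{12}(n_a^3-n_a)\big)$.
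\end{thm}

A unit vector $F$ thus defines a probability measure $|\wh F|^2d\mu_N$ on string configurations. We call it the law of the \emph{fragments} of $F$. The name is justified by the following standard fact, proved in Appendix \ref{app:tof}.

\begin{prop}\label{prop:tof}
Let $x(t)\in W_N$ have density $|e^{-\I tH_N}F|^2$. As $t\to\infty$, $x(t)/2t$ converges in law to the nondecreasing vector in which each $k_a$ is repeated $n_a$ times.
\end{prop}

Our initial data are built from two piecewise $C^1$ functions $r\ge0$ and $v$ on $[0,1]$, with $r\not\equiv0$. They describe the amplitude and the local momentum of the condensate. We write $\varrho=r^2$ and
\[
\varphi_L(x)=r(x/L)\exp\Big(\I\int_0^xv(y/L)\,dy\Big)\mathbf 1_{[0,L]}(x),\qquad e_N(x_1,\dots,x_N)=\prod_j\varphi_L(x_j).
\]
The \emph{flat} case is the one where $\varrho$ is constant and $v=0$.

\subsection{Law of large numbers}

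For a number $\varrho\ge0$ and integers $s\ge0$, $n\ge1$, define
\begin{gather}
T_s(k;\varrho)=\sum_{p=0}^s\binom{2s+1-p}{p}(4\varrho)^p\prod_{j=1}^{s-p}(j^2+4k^2),\label{eq:T}\\
Y_n=\frac{(4\varrho)^{2n}\big((n+1)^2+4k^2\big)}{4k^2\,T_{n-1}T_{n+1}},\qquad
\rho_n(k;\varrho)=\frac{\varrho}{4\pi}\,\partial_\varrho\log(1+Y_n).\label{eq:rho}
\end{gather}

\begin{thm}\label{thm:main}
Let $N=N(L)$ satisfy $N/L\to\int_0^1\varrho(x)\,dx$, and let $(n_a,k_a)$ be the fragments of $e_N/\|e_N\|$. For every bounded continuous $h$ on $\zz_{\ge1}\times\rr$ and every $\delta>0$ there is $\gamma>0$ such that, for large $L$,
\[
\pp\bigg(\Big|\frac1L\sum_an_ah(n_a,k_a)-\sum_{n\ge1}n\int_0^1\!dx\int_\rr dk\,h(n,k)\,\rho_n\big(k-v(x);\varrho(x)\big)\Big|>\delta\bigg)\le e^{-\gamma L}.
\]
Moreover $\sum_nn\int_\rr\rho_n(k;\varrho)\,dk=\varrho$ for every $\varrho\ge0$.
\end{thm}

The integrals of the $\rho_n$ have a spectral description. Let $J_s$ be the symmetric tridiagonal matrix with diagonal $-s,-s+1,\dots,s$ and off-diagonal entries $2\sqrt\varrho$. It has $s$ positive eigenvalues $E_1<\dots<E_s$, and we put
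\begin{equation}\label{eq:m}
m_s=\frac\varrho4\,\partial_\varrho(E_1+\dots+E_s),\qquad m_0=0.
\end{equation}

\begin{cor}\label{cor:count}
In the flat case, the number of fragments with at least $s$ particles, divided by $L$, converges in probability to $m_s-m_{s-1}$. In particular the total number of fragments per unit length converges to $\varrho/\sqrt{1+8\varrho}$. If $\varrho\to\infty$ and $s/(4\sqrt\varrho)\to\xi>0$, then
\begin{equation}\label{eq:weyl}
\frac{m_s-m_{s-1}}{\sqrt\varrho}\longrightarrow\frac1\pi\sqrt{(1-\xi^2)_+}\,.
\end{equation}
\end{cor}

\begin{rem}\mbox{}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Put $\eta_n=1/Y_n$ and $\eta_0=0$. Then
\[
\eta_1=\frac{k^2\big(1+4\varrho+12\varrho^2+(5+16\varrho)k^2+4k^4\big)}{4\varrho^2(1+k^2)},
\]
and \eqref{eq:Tsys} below gives $\eta_n(k+\frac\I2)\eta_n(k-\frac\I2)=(1+\eta_{n-1})(1+\eta_{n+1})$. These are the formulas which define the solution in \cite{PCE1,PCE2}.
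\item For $\varrho>0$ every $\rho_n$ is positive, so fragments of all sizes appear with positive density. On the other hand no mass is lost in the limit. The largest fragment therefore contains $o(N)$ particles, and the gas does not collapse.
\item As $\varrho\to0$, $Y_n$ is asymptotic to $(4\varrho)^{2n}\,4k^2/(n^2+4k^2)$ times the square of $\prod_{j=0}^{n-1}(j^2+4k^2)^{-1}$. This product is the ratio of Gamma functions attached to a pair of $n$-strings in the flat moment formula of \cite[Section 5]{OQR}.
\item The limit $\varrho\to\infty$ is the limit of weak coupling. The right side of \eqref{eq:weyl} is the Weyl law for the Zakharov--Shabat eigenvalues of a long box, which defines the classical soliton gas of \cite{GAZ}.
\item We make no claim about the Bethe equations on a ring, or about the relaxation of local observables. The theorem describes the conserved string content of the gas on the line, or equivalently the limit $t\to\infty$ followed by $L\to\infty$.
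\end{enumerate}
\end{rem}

\subsection{Generating function and its relation to the pairing}

It is convenient to let $N$ be a Poisson variable with mean $\|\varphi_L\|^2$. We denote the resulting law by $\pp_L$, so that
\begin{equation}\label{eq:EL}
\ee_L[\Phi]=e^{-\|\varphi_L\|^2}\sum_{N\ge0}\int\Phi\,|\wh e_N|^2\,d\mu_N.
\end{equation}
For an integer $s\ge1$ let $t_s(\la)=(\la+\frac{\I s}2)/(\la-\frac{\I s}2)$. Its product over a string telescopes:
\begin{equation}\label{eq:tau}
\prod_{j=1}^nt_s\big(k+\I(j-\tfrac{n+1}2)\big)=\prod_{y\in\mathcal Y_{s,n}}\frac{k+\I y}{k-\I y}=:\tau_{s,n}(k),
\end{equation}
where $\mathcal Y_{s,n}=\{\frac{|n-s|+1}2,\frac{|n-s|+3}2,\dots,\frac{n+s-1}2\}$ has $\min(n,s)$ elements. Our generating functions are built from the products $\prod_a\tau_{s,n_a}(k_a-w)$.

Let us compare these products with the pairing. The comparison is only a guide, and the proofs do not rely on it. When the imaginary parts are large, the overlap of a Bethe function with the half-flat state is \cite{LC}
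\[
\int_{0<x_1<\dots<x_N}\psi_\la(x)\,dx=\prod_j\frac\I{\la_j}\prod_{i<j}\frac{\la_i+\la_j-\I}{\la_i+\la_j}.
\]
In the flat limit only residues of this expression survive. They are carried by configurations made of pairs $(n,k)$, $(n,-k)$ and of unpaired strings at $k=0$ \cite{LC,OQR}. On any such configuration $\prod_a\tau_{s,n_a}(k_a-u)=\prod_a\tau_{s,n_a}(-k_a-u)$. Hence the vector obtained by multiplying the flat state by the first product should be invariant under reflection of space, except near the two ends of the interval.

We will see that this vector is a product of matrices of size $s+1$. Reflection invariance then corresponds to a matrix $\Gamma$ which conjugates each factor to its transpose. We find $\Gamma$ in Proposition \ref{prop:gamma}, and the polynomial $T_s$ is essentially $\tr\Gamma\Gamma^*$. The same matrix gives a precise form of the pairing at positive density.

\begin{thm}\label{thm:pair}
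In the flat case, for all $s\ge1$ and $u\in\rr$,
\[
\lim_{L\to\infty}\ee_L\Big[\prod_a\tau_{s,n_a}(k_a-u)\,\tau_{s,n_a}(k_a+u)\Big]=\frac{T_s(u;0)}{T_s(u;\varrho)}.
\]
\end{thm}

The product has a number of factors of order $L$, each one a phase which is odd in $k_a$. If the signs of the $k_a$ were independent its expectation would tend to zero. The theorem shows that the phases largely cancel.

\section{Generating function: reduction to a matrix equation}\label{sec:gen}

Fix $s\ge1$. On $\cc^{s+1}$, with orthonormal basis $\ket0,\dots,\ket s$, define
\[
\nm\ket m=m\ket m,\qquad S_-\ket m=\gamma_m\ket{m-1},\qquad S_+=S_-^*,\qquad\gamma_m=\sqrt{m(s-m+1)}.
\]
Then $S_+S_-\ket m=\gamma_m^2\ket m$ and $[S_+,S_-]=2\nm-s$. We write $\varphi$ for $\varphi_L$.

\subsection{The matrix product}

For $\im w>-\frac12$ let
\[
A(x)=-\tfrac12S_+S_-+\I w\,\nm-\varphi(x)S_+,\qquad R(x)=\varphi(x)+S_-,
\]
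and let $G(x,y)$ solve $\partial_xG=A(x)G$ with $G(y,y)=1$. For $0<x_1<\dots<x_N<x$ put
\[
V(x;x_1,\dots,x_N)=G(x,x_N)R(x_N)G(x_N,x_{N-1})\cdots R(x_1)G(x_1,0)\ket0.
\]
Since $\bra0A=0$, the number $F_N(x_1,\dots,x_N)=\bra0V(x;x_1,\dots,x_N)$ does not depend on $x$. We set $F_N=0$ when $x_1<0$. (This is a continuous matrix product state in the sense of \cite{VC}.)

To the right of $L$ the matrix $A$ is diagonal and $R=S_-$ only lowers the level. Let $\varepsilon=\min_{1\le m\le s}(\frac12\gamma_m^2+m\im w)$, which is positive because $\gamma_m^2\ge m$. Then
\begin{equation}\label{eq:decay}
|\bra mV(x;\cdot)|\le Ce^{-\varepsilon(x-L)_+}\ \ (m\ge1),\qquad|F_N|\le Ce^{-\varepsilon(x_N-L)_+},
\end{equation}
where $C$ depends on $N$, $s$, $\varphi$ and is locally uniform in $w$. In particular $F_N\in L^1\cap L^2$.

\begin{prop}\label{prop:diag}
For every string configuration, $\wh F_N=\prod_a\tau_{s,n_a}(k_a-w)\,\wh e_N$.
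\end{prop}

\begin{proof}
Fix the configuration $\la$. Both sides are analytic in $\im w>-\frac12$, by \eqref{eq:decay}, \eqref{eq:tau} and the boundedness of $\psi_{-\la}$. We may therefore assume that $\im w$ is as large as we like.

Let $z_j=\frac s2+\I(\la_j-w)$, so that $t_s(\la_j-w)=(z_j-s)/z_j$. For disjoint $I,J\subset\{1,\dots,N\}$ put
\[
g(I,J)=\prod_{i\in I,\,j\in J}\frac{z_i-z_j-1}{z_i-z_j}.
\]
Computing the residues at infinity of $z^p\prod_{j\in J}\frac{z-z_j\mp1}{z-z_j}$ for $p=0,1$ gives, when $|J|=m$,
\begin{equation}\label{eq:sums}
\begin{gathered}
\sum_{j\in J}g(J\setminus j,j)=m,\qquad\sum_{j\in J}z_j\,g(J\setminus j,j)=\sum_{j\in J}z_j+\binom m2,\\
\sum_{j\in J}z_j\,g(j,J\setminus j)=\sum_{j\in J}z_j-\binom m2.
\end{gathered}
\end{equation}

Let $V_I(x)$ be the integral of $\psi_{-\la_I}V(x;\cdot)$ over $0<x_1<\dots<x_{|I|}<x$. Let $y_I(x)$ be the same integral with $e_{|I|}$ in place of $V$. Sorting the terms of \eqref{eq:bethe} according to the label of the last particle gives
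\begin{align}
V_I'&=AV_I+R\sum_{j\in I}e^{-\I\la_jx}g(I\setminus j,j)V_{I\setminus j},\label{eq:VI}\\
y_I'&=\varphi\sum_{j\in I}e^{-\I\la_jx}g(I\setminus j,j)\,y_{I\setminus j}.\label{eq:yI}
\end{align}
For $|J|=m$ introduce the row vector
\[
\chi_J(x)=\gamma_1\cdots\gamma_m\prod_{j\in J}\frac{e^{-\I\la_jx}}{z_j}\;\bra m,
\]
which is zero by convention if $m>s$. Put
\[
M_U=\sum_{I\sqcup J=U}g(I,J)\,\chi_JV_I.
\]

We differentiate $M_U$ using \eqref{eq:VI}. In the terms coming from the sum over $j$ we move the label $j$ from the first set to the second, using $g(I\cup j,J\setminus j)g(I,j)=g(I,J)g(j,J\setminus j)$. The result is $M_U'=\sum_{I\sqcup J=U}g(I,J)\,\Theta_JV_I$, with
\[
\Theta_J=\chi_J'+\chi_JA+\sum_{j\in J}g(j,J\setminus j)\,e^{-\I\la_jx}\chi_{J\setminus j}R.
\]
The part of $\Theta_J$ which does not contain $\varphi$ vanishes. Indeed,
\[
\chi_J'+\chi_J\big(-\tfrac12S_+S_-+\I w\nm\big)=-\Big(\sum_{j\in J}z_j-\binom m2\Big)\chi_J,\qquad e^{-\I\la_jx}\chi_{J\setminus j}S_-=z_j\chi_J,
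\]
and the two contributions cancel by \eqref{eq:sums}.

For the remaining part, note that $\omega_J=z_j^{-1}e^{-\I\la_jx}\chi_{J\setminus j}$ does not depend on $j\in J$, and that $\chi_JS_+=m(s-m+1)\,\omega_J$. Using \eqref{eq:sums} again,
\[
\Theta_J=\varphi\Big(\sum_{j\in J}z_j-\binom m2-m(s-m+1)\Big)\omega_J=\varphi\sum_{j\in J}(z_j-s)\,g(J\setminus j,j)\,\omega_J.
\]
Since $g(I,J)g(J\setminus j,j)=g(I,J\setminus j)g(U\setminus j,j)$, we conclude that
\[
M_U'=\varphi\sum_{j\in U}t_s(\la_j-w)\,e^{-\I\la_jx}g(U\setminus j,j)\,M_{U\setminus j}.
\]
We also have $M_\emptyset=y_\emptyset=1$, and $M_U(0)=y_U(0)=0$ for $U\neq\emptyset$. Comparing with \eqref{eq:yI}, induction on $|U|$ gives $M_U=y_U\prod_{j\in U}t_s(\la_j-w)$.

Finally take $U=\{1,\dots,N\}$ and let $x\to\infty$. For large $\im w$, the terms of $M_U$ with $J\ne\emptyset$ tend to zero by \eqref{eq:decay}. The term with $J=\emptyset$ tends to $\wh F_N(\la)$, and $y_U$ tends to $\wh e_N(\la)$.
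\end{proof}

\subsection{The matrix equation}

For numbers $r\ge0$ and $u\in\rr$ define
\begin{equation}\label{eq:L}
B=S_-+2r,\qquad K=-\tfrac12B^*B+\I u\,\nm,\qquad\cL_{r,u}X=KX+XK^*+BXB^*.
\end{equation}
Since $K+K^*=-B^*B$, we have $\tr\cL_{r,u}X=0$. When $\varphi=r$ and $w=u+\I\theta$, the matrices above are
\begin{equation}\label{eq:AR}
A=K+rB-\theta\nm,\qquad R=B-r.
\end{equation}

\begin{prop}\label{prop:ode}
Let $u\in\rr$ and $|\theta|\le\frac14$, and let $X$ solve
\begin{equation}\label{eq:ode}
X'=\cL_{r(x/L),\,u-v(x/L)}X-\theta(\nm X+X\nm),\qquad X(0)=\ket0\bra0.
\end{equation}
Then $X(x)$ is positive semidefinite and
\[
2^{-s}\tr X(L)\le\ee_L\Big[\prod_a|\tau_{s,n_a}(k_a-u-\I\theta)|^2\Big]\le2^s\tr X(L).
\]
\end{prop}

\begin{proof}
Take $w=u+\I\theta$. By \eqref{eq:EL}, Proposition \ref{prop:diag} and Theorem \ref{thm:planch}, the expectation equals $e^{-\|\varphi\|^2}\sum_N\|F_N\|^2$. This is $\lim_{x\to\infty}\bra0X_0(x)\ket0$, where
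\[
X_0(x)=e^{-\int_0^x|\varphi|^2}\sum_{N\ge0}\int_{0<x_1<\dots<x_N<x}VV^*.
\]
The series is the Dyson expansion of the solution of $X_0'=AX_0+X_0A^*+RX_0R^*-|\varphi|^2X_0$.

On $[0,L]$ let $\alpha(x)=\int_0^xv(y/L)\,dy$ and $X=e^{-\I\alpha\nm}X_0e^{\I\alpha\nm}$. This conjugation replaces $\varphi$ by $r$ and $u$ by $u-v$, and multiplies $R$ by a phase. By \eqref{eq:AR}, $X$ solves \eqref{eq:ode}.

For $x>L$ the diagonal entries $p_m$ of $X_0$ satisfy $p_m'=-(\gamma_m^2+2\theta m)p_m+\gamma_{m+1}^2p_{m+1}$. Therefore
\[
p_0(\infty)=\sum_mp_m(L)\prod_{j=1}^m\frac{\gamma_j^2}{\gamma_j^2+2\theta j},
\]
and each factor in the product lies between $\frac12$ and $2$.
\end{proof}

\section{Generating function: pairing structure}\label{sec:pair}

In this section $r\ge0$ and $u\in\rr$ are constants. We write $\varrho=r^2$, $a=4\varrho$ and $\cL=\cL_{r,u}$.

\subsection{The reflection matrix}

The matrix $K$ is symmetric and the transpose of $B$ is $B^*$. The next result is thus the reflection invariance described in Section \ref{sec:main}. For $r>0$ let $\Pi\ket m=\ket{s-m}$ and
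\[
\Omega=\Big(1+\frac{S_-}{2r}\Big)^{-1+2\I u}=\sum_{m=0}^s\frac{(1-2\I u)_m}{m!}\Big(-\frac{S_-}{2r}\Big)^m,\qquad\Gamma=\Omega\Pi,
\]
where $(b)_m=b(b+1)\cdots(b+m-1)$. The matrix $\Gamma$ is invertible.

\begin{prop}\label{prop:gamma}
$K\Gamma=\Gamma K$ and $B\Gamma=\Gamma B^*$.
\end{prop}

\begin{proof}
For any power series $f$, evaluated at $S_-$, the commutation relations give
\[
\nm f=f\nm-S_-f',\qquad S_+f=fS_++f'\,(2\nm-s)-S_-f''.
\]
Put $\beta=1-2\I u$, so that $\Omega$ is a multiple of $B^{-\beta}$. Then
\begin{align*}
B^*B\,B^{-\beta}&=B^{-\beta}\big(BB^*+(1-\beta)(2\nm-s)\big)+\beta(1-\beta)S_-B^{-\beta-1},\\
\nm B^{-\beta}&=B^{-\beta}\nm+\beta S_-B^{-\beta-1}.
\end{align*}
In $KB^{-\beta}$ the last terms cancel, because $1-\beta=2\I u$. We obtain
\[
K\Omega=\Omega\big(-\tfrac12BB^*+\I u(s-\nm)\big).
\]
Conjugation by $\Pi$ exchanges $B$ with $B^*$ and $\nm$ with $s-\nm$, which gives the first identity. The second holds because $B$ commutes with $\Omega$.
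\end{proof}

\subsection{The stationary state}

Define $q_0=0$ and
\begin{equation}\label{eq:q}
q_s(u;\varrho)=\tfrac12\varrho\,\partial_\varrho\log T_s(u;\varrho).
\end{equation}

\begin{prop}\label{prop:stat}
Zero is an algebraically simple eigenvalue of $\cL$, and all other eigenvalues have negative real part. The kernel is spanned by $\sigma=\Gamma\Gamma^*/\tr\Gamma\Gamma^*$ if $r>0$, and by $\sigma=\ket0\bra0$ if $r=0$. Furthermore $\tr(\nm\sigma)=q_s(u;\varrho)$, and $\tr\Gamma\Gamma^*=a^{-s}T_s(u;\varrho)$ for $r>0$.
\end{prop}

\begin{proof}
If $r=0$ then $\cL$ is triangular in the basis $\ket m\bra{m'}$, with diagonal entries $-\frac12(\gamma_m^2+\gamma_{m'}^2)+\I u(m-m')$, and the claims follow. Let $r>0$. By Proposition \ref{prop:gamma},
\[
\cL(\Gamma\Gamma^*)=\Gamma(K+K^*+B^*B)\Gamma^*=0.
\]

For the spectrum we follow the argument of \cite{Fri}. The dual map $\cL^\dagger Z=K^*Z+ZK+B^*ZB$ satisfies
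\[
\cL^\dagger(Z^*Z)-(\cL^\dagger Z)^*Z-Z^*\cL^\dagger Z=[B,Z]^*[B,Z].
\]
If $\cL^\dagger Z=\zeta Z$ with $Z\neq0$, taking the trace against $\sigma$ gives
\[
-2\operatorname{Re}\zeta\,\tr(\sigma Z^*Z)=\tr\big(\sigma[B,Z]^*[B,Z]\big).
\]
Since $\sigma$ is positive definite, $\operatorname{Re}\zeta\le0$, and equality forces $[B,Z]=0$. In that case the same argument applies to $Z^*$. Hence $Z$ commutes with $S_\pm$, so it is a scalar and $\zeta=0$. There is no Jordan block, because $\cL^\dagger Z=1$ would contradict $\tr(\sigma\cL^\dagger Z)=0$.

Finally, $\Gamma\Gamma^*=\Omega\Omega^*$ and $\bra lS_-^mS_+^m\ket l=m!^2\binom{l+m}m\binom{s-l}m$. Therefore
\[
\bra l\Gamma\Gamma^*\ket l=\sum_{m=0}^{s-l}a^{-m}\binom{l+m}m\binom{s-l}m\prod_{j=1}^m(j^2+4u^2).
\]
For fixed $m$ the products of binomials sum over $l$ to $\binom{s+m+1}{2m+1}$. They are symmetric under $l\mapsto s-m-l$, so the mean of $l$ with these weights is $\frac12(s-m)$. Substituting $p=s-m$ gives both formulas.
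\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
Take $w=u$, and let $\check F(x_1,\dots,x_N)=F(L-x_N,\dots,L-x_1)$. By \eqref{eq:bethe}, the transform of $\check F$ is $e^{-\I L\sum_j\la_j}\wh F(-\la)$. Since $\check e_N=e_N$, Proposition \ref{prop:diag} shows that $\check F_N$ has transform $\prod_a\tau_{s,n_a}(-k_a-u)\,\wh e_N$. The complex conjugate of $\tau_{s,n}(-k-u)$ is $\tau_{s,n}(k+u)$. The expectation in the theorem thus equals
\[
e^{-\varrho L}\sum_{N\ge0}\int_{W_N}\overline{\check F_N}\,F_N.
\]

Only $[0,L]^N$ contributes to the integral. There $A$ and $R$ are constant, $R$ is real, and $\check F_N$ is the same matrix product read in the opposite order. By the Dyson expansion the sum equals $\bra0X(L)\ket0$, where $X(0)=\ket0\bra0$ and
\[
X'=AX+X\bar A+RXR-\varrho X=KX+XK^*+BXB.
\]
Here we used \eqref{eq:AR} and $\bar K=K^*$. The adjoints of the identities in Proposition \ref{prop:gamma} show that $(X\Gamma^*)'=\cL(X\Gamma^*)$. By Proposition \ref{prop:stat}, $X(L)\Gamma^*$ converges to $\bra0\Gamma^*\ket0\,\sigma$. Hence
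\[
\bra0X(L)\ket0\longrightarrow\frac{|\bra0\Gamma\ket0|^2}{\tr\Gamma\Gamma^*}.
\]
The numerator is $|\bra0\Omega\ket s|^2=a^{-s}\prod_{j=1}^s(j^2+4u^2)=a^{-s}T_s(u;0)$.
\end{proof}

\subsection{A tridiagonal determinant}

Write $P_y(k)=2y/(k^2+y^2)$. We denote Fourier transforms by $\wt f(p)=\int e^{-\I pk}f(k)\,dk$, so that $\wt P_y(p)=2\pi e^{-y|p|}$.

\begin{lem}\label{lem:T}
Let $\varrho>0$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $T_s(k)=\prod_{j=1}^s(E_j^2+4k^2)$, with all $E_j>1$, and $\int q_s\,dk=2\pi m_s$.
\item The function $\rho_n$ is positive and integrable, and
\[
2\pi\wt\rho_n=2\cosh(p/2)\,\wt q_n-\wt q_{n+1}-\wt q_{n-1}.
\]
\item $\liminf_{s\to\infty}m_s\ge\varrho$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The tridiagonal determinant with diagonal $b,b+1,\dots,b+M-1$ and off-diagonal entries $\sqrt a$ equals the Lommel polynomial
\[
\sum_p(-a)^p\binom{M-p}p(b+p)_{M-2p}.
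\]
Indeed, both satisfy $\Delta_M=(b+M-1)\Delta_{M-1}-a\Delta_{M-2}$, with the same initial values. Taking $M=2s+1$ and $b=\nu-s$ gives
\[
D_s(\nu):=\det(\nu+J_s)=(-1)^s\nu\,T_s(k),\qquad\nu=2\I k.
\]
The eigenvalues of $J_s$ are real and simple, and $D_s$ is odd. So they are $0,\pm E_1,\dots,\pm E_s$, they are smooth in $\varrho$, and the product formula follows. For $0\le\nu\le1$ all terms of \eqref{eq:T} are nonnegative and the last one is positive. Hence $E_1>1$. Now \eqref{eq:q} gives
\begin{equation}\label{eq:qP}
q_s=\sum_{j=1}^s\frac\varrho4(\partial_\varrho E_j)\,P_{E_j/2},
\end{equation}
whose integral is $2\pi m_s$.

(b) Take two solutions of $y_{j+1}=(\nu+j)y_j-ay_{j-1}$, and let $[i,j]$ be the $2\times2$ minors of the array they form, normalized so that $[i,i+1]=a^i$. Then $a^{-i}[i,j]$ is the tridiagonal determinant with diagonal $\nu+i+1,\dots,\nu+j-1$. The Pl\"ucker relation for the indices $-n-2,-n,n,n+2$ reads
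\[
D_n(\nu-1)D_n(\nu+1)-D_{n+1}(\nu)D_{n-1}(\nu)=a^{2n}\big(\nu^2-(n+1)^2\big).
\]
In terms of \eqref{eq:rho}, this says that
\begin{equation}\label{eq:Tsys}
1+Y_n=\frac{(1+4k^2)\,T_n(k+\frac\I2)\,T_n(k-\frac\I2)}{4k^2\,T_{n-1}(k)\,T_{n+1}(k)}.
\end{equation}
Consequently
\[
2\pi\rho_n=q_n(k+\tfrac\I2)+q_n(k-\tfrac\I2)-q_{n+1}(k)-q_{n-1}(k).
\]
We have $P_y(k+\frac\I2)+P_y(k-\frac\I2)=P_{y-1/2}(k)+P_{y+1/2}(k)$. Since $E_j>1$, integrability and the Fourier transform follow from \eqref{eq:qP}. Positivity holds because $T_{n-1}T_{n+1}$ is a polynomial of degree $2n$ in $\varrho$ with positive coefficients, so that $Y_n$ increases with $\varrho$.

(c) Write $T_s(k;\varrho)/T_s(k;0)=1+\sum_{p=1}^sc_p$, where $c_p$ is the term of degree $p$ in $\varrho$. Then $c_1=2sa/(s^2+4k^2)$. The inequality $s!/(s-p)!\ge(s/e)^p$ gives $0\le c_p\le(2e^2a/s)^p/p!$. Therefore
\[
q_s=\frac{\sum_ppc_p}{2(1+\sum_pc_p)}=\frac{sa}{s^2+4k^2}+O(s^{-2}),
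\]
and $sq_s(sy)\to a/(1+4y^2)$. The limit has integral $2\pi\varrho$, and Fatou's lemma gives the claim.
\end{proof}

The last display also shows that $0\le q_s\le C/(1+k^2)$ for fixed $s$, uniformly for bounded $\varrho$. By (b), the integrals $\int\rho_n\,dk$ are then bounded for bounded $\varrho$ as well. This justifies the uses of Fubini's theorem below. At $\varrho=0$ both $q_s$ and $\rho_n$ vanish.

\section{Law of large numbers}\label{sec:lln}

We return to general profiles $r$ and $v$. Let $\kappa_{s,n}=\sum_{y\in\mathcal Y_{s,n}}P_y$, and define
\[
Q_s(u)=\sum_a\kappa_{s,n_a}(u-k_a),\qquad\bar q_s(u)=\int_0^1q_s\big(u-v(x);\varrho(x)\big)\,dx.
\]
Call a family of events \emph{overwhelming} if their complements have $\pp_L$-probability at most $e^{-\gamma L}$, for some $\gamma>0$ and all large $L$.

\subsection{Concentration}

\begin{prop}\label{prop:conc}
For all $s\ge1$, $u\in\rr$ and $\delta>0$, the event $|Q_s(u)/L-\bar q_s(u)|\le\delta$ is overwhelming.
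\end{prop}

\begin{proof}
By Proposition \ref{prop:stat}, the range of $\cL_{r,u}^\dagger$ consists of the matrices $Z$ with $\tr(\sigma Z)=0$. We can therefore find a Hermitian matrix $\Phi(r,u)$ with
\[
\cL_{r,u}^\dagger\Phi=\nm-q_s(u;r^2).
\]
The maps $\cL^\dagger_{r,u}$ have constant rank, so $\Phi$ can be chosen smooth in $r\geq0$ and $u$, for instance by using the Moore--Penrose inverse.

Let $X$ solve \eqref{eq:ode}, and put
\[
f(x)=\tr\Big[\Big(1+2\theta\,\Phi\big(r(x/L),u-v(x/L)\big)\Big)X(x)\Big].
\]
For small $|\theta|$ we have $\frac12\tr X\le f\le\frac32\tr X$, because $X$ is positive semidefinite. In $f'$ the term $-2\theta\tr(\nm X)$ is cancelled by the choice of $\Phi$, and we are left with
\[
f'=\Big(-2\theta\,q_s\big(u-v(x/L);\varrho(x/L)\big)+O(\theta^2)+O(1/L)\Big)f.
\]
This holds away from the finitely many discontinuities of $r$ and $v$, at each of which $f$ changes by a bounded factor. Integrating and using Proposition \ref{prop:ode},
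\begin{equation}\label{eq:cgf}
\log\ee_L\Big[\prod_a|\tau_{s,n_a}(k_a-u-\I\theta)|^2\Big]=-2\theta L\,\bar q_s(u)+O(\theta^2L+1).
\end{equation}

On the other hand,
\[
\log\left|\frac{k-\I\theta+\I y}{k-\I\theta-\I y}\right|^2=-\int_{-\theta}^\theta P_{y+b}(k)\,db.
\]
For $y\ge\frac12$ and $|b|\le|\theta|$, the ratio $P_{y+b}/P_y$ lies between $1-2|\theta|$ and $(1-2|\theta|)^{-1}$. The product in \eqref{eq:cgf} therefore equals $e^{-2\theta Q'}$, where $Q'$ lies between $(1-2|\theta|)Q_s(u)$ and $(1-2|\theta|)^{-1}Q_s(u)$. Apply Markov's inequality with $\theta>0$ for the lower deviation and with $\theta<0$ for the upper one. Each deviation has probability at most $\exp(-2|\theta|\delta L+C\theta^2L+C)$. It remains to fix $|\theta|$ small.
\end{proof}

\subsection{Inversion}

The following is the string-charge duality of \cite{IQDB} in our setting.

\begin{lem}\label{lem:inv}
Let $\nu_n$ be measures on $\rr$ with $\sum_nn\nu_n(\rr)<\infty$. Put $f_s=\sum_n\kappa_{s,n}*\nu_n$ and $f_0=0$. Then $\int f_s=2\pi\sum_n\min(n,s)\nu_n(\rr)$ and
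\[
2\pi\wt\nu_n=2\cosh(p/2)\,\wt f_n-\wt f_{n+1}-\wt f_{n-1}.
\]
\end{lem}

\begin{proof}
The first claim follows from $|\mathcal Y_{s,n}|=\min(n,s)$. Summing a geometric progression, for $p\ne0$,
\[
\wt\kappa_{s,n}(p)=2\pi\,\frac{e^{-|n-s||p|/2}-e^{-(n+s)|p|/2}}{2\sinh(|p|/2)}.
\]
This vanishes at $s=0$ and satisfies $2\cosh(p/2)\wt\kappa_{s,n}-\wt\kappa_{s+1,n}-\wt\kappa_{s-1,n}=2\pi\mathbf 1_{s=n}$. The case $p=0$ follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first work under $\pp_L$. Let $\bar\varrho=\int_0^1\varrho$ and $\xi_L=L^{-1}\sum_an_a\delta_{(n_a,k_a)}$. The mass of $\xi_L$ is $N/L$, and the event $|N/L-\bar\varrho|\le\delta$ is overwhelming for every $\delta>0$.

Let $\mathcal M$ be the set of measures on $\zz_{\ge1}\times\rr$ of mass at most $\bar\varrho+1$. It is compact in the vague topology. Since $\kappa_{s,n}\le4s$, the function $(n,k)\mapsto\kappa_{s,n}(u-k)/n$ vanishes at infinity. Its integral $\Lambda_{s,u}$ is therefore a continuous functional on $\mathcal M$. By Lemma \ref{lem:inv} these functionals separate the points of $\mathcal M$. Also $\Lambda_{s,u}(\xi_L)=Q_s(u)/L$.

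By Proposition \ref{prop:conc}, any finite number of the conditions $\Lambda_{s,u}=\bar q_s(u)$ are satisfied within $\delta$ by $\xi_L$ with overwhelming probability. Compactness gives a measure $\xi\in\mathcal M$ of mass at most $\bar\varrho$ which satisfies all of them exactly, and $\xi$ is unique. By compactness again, every vague neighbourhood of $\xi$ contains a set defined by finitely many approximate conditions. So it contains $\xi_L$ with overwhelming probability.

Write $\xi(\{n\}\times dk)=n\nu_n(dk)$. Lemma \ref{lem:inv} with $f_s=\bar q_s$, together with Lemma \ref{lem:T}(b), identifies
\[
\nu_n(dk)=\Big(\int_0^1\rho_n\big(k-v(x);\varrho(x)\big)\,dx\Big)dk.
\]
Moreover, by Lemma \ref{lem:T}(a),
\begin{equation}\label{eq:mass}
\sum_n\min(n,s)\,\nu_n(\rr)=\int_0^1m_s(\varrho(x))\,dx.
\end{equation}
Letting $s\to\infty$, Lemma \ref{lem:T}(c) and Fatou's lemma show that $\xi$ has mass at least $\bar\varrho$, hence exactly $\bar\varrho$. For a constant profile this is the last assertion of the theorem.

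Given $\delta>0$, choose a compactly supported continuous $0\le\chi\le1$ with $\xi(1-\chi)<\delta$. Then $\xi_L(1-\chi)=N/L-\xi_L(\chi)<2\delta$ with overwhelming probability. Applying the vague convergence to $h\chi$ proves the estimate under $\pp_L$ for every bounded continuous $h$.

Finally, the law of the fragments of $e_N/\|e_N\|$ is $\pp_L$ conditioned on having $N$ particles. Since $N/L\to\bar\varrho$, this event has probability $e^{-o(L)}$, and the exponential bound survives the conditioning.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Take $h(n,k)=\mathbf 1_{n\ge s}/n$ in Theorem \ref{thm:main}. By \eqref{eq:mass} the limit is $\sum_{n\ge s}\nu_n(\rr)=m_s-m_{s-1}$. For $s=1$ we have $E_1=\sqrt{1+8\varrho}$, so $m_1=\varrho/\sqrt{1+8\varrho}$. The limit \eqref{eq:weyl} is proved in Appendix \ref{app:weak}.
\end{proof}

\appendix

\section{Weak coupling asymptotics}\label{app:weak}

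Write $J_s(b)$ for the matrix $J_s$ with off-diagonal entries $b$, and let $\Lambda=2\sqrt\varrho$. Since $\tr|J_s|=2\sum_jE_j$, definition \eqref{eq:m} says that
\[
m_s=\frac1{16}\,\partial_\beta\tr|J_s(\beta\Lambda)|\Big|_{\beta=1}.
\]
Let $\Lambda\to\infty$ with $s/2\Lambda\to\xi$. Then for every $\beta>0$,
\[
\Lambda^{-2}\tr|J_s(\beta\Lambda)|\longrightarrow\int_{-2\xi}^{2\xi}dy\int_{-\pi}^{\pi}\frac{dp}{2\pi}\,|y+2\beta\cos p|.
\]
This is an instance of the theorem of Kac, Murdock and Szeg\H o \cite{KMS}. It follows by computing the traces of powers of the uniformly bounded matrices $J_s/\Lambda$, and approximating $|\cdot|$ uniformly by polynomials.

The left side is convex in $\beta$, so the derivatives converge as well. At $\beta=1$ the derivative of the inner integral is $\frac4\pi\sqrt{(1-y^2/4)_+}$. Hence
\[
\frac{m_s}{\Lambda^2}\longrightarrow\frac1\pi\int_0^\xi\sqrt{(1-y^2)_+}\,dy.
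\]
By \eqref{eq:mass} the sequence $s\mapsto m_s$ is concave, and the limit is differentiable in $\xi$. The increments therefore converge too: $2(m_s-m_{s-1})/\Lambda\to\pi^{-1}\sqrt{(1-\xi^2)_+}$. This is \eqref{eq:weyl}.

\section{Time of flight}\label{app:tof}

\begin{proof}[Proof of Proposition \ref{prop:tof}]
Let $O$ be a relatively open subset of $\overline{W_N}$. Let $\mathcal O$ be the set of string configurations whose vector of repeated $k_a$ lies in $O$. For a smooth function $g$ with compact support in $\mathcal O$, put
\[
\Psi_t=\int g\,e^{-\I tE}\psi_\la\,d\mu_N.
\]
This is the image of $ge^{-\I tE}$ under the adjoint of the transform. By Theorem \ref{thm:planch}, $\|\Psi_t\|\le\|g\|$ and $\langle\Psi_t,e^{-\I tH_N}F\rangle=\langle g,\wh F\rangle$.

By \eqref{eq:cluster}, $\Psi_t$ is a finite sum of terms of the following form. Each is the product of a factor which decays exponentially in the diameters of the clusters, and a wave packet
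\[
\int g_1(\vec k)\,e^{\I\sum_an_a(k_aX_a-tk_a^2)}\,d\vec k,
\]
where $g_1$ is smooth and supported in the support of $g$. The $L^2$ norm of the packet in $\vec X$ does not depend on $t$. By integration by parts, its norm on the set where $\vec X/2t$ is at distance more than $\delta$ from the support of $g_1$ tends to zero. The region where some cluster has diameter larger than $\delta t$ is negligible because of the first factor. Taking $\delta$ small, we see that the norm of $\Psi_t$ outside $2tO$ tends to zero.

It follows that
\[
|\langle g,\wh F\rangle|\le\|g\|\,\liminf_{t\to\infty}\big\|\mathbf 1_{2tO}\,e^{-\I tH_N}F\big\|.
\]
Optimizing over $g$ gives $\liminf_t\pp(x(t)/2t\in O)\ge\int_{\mathcal O}|\wh F|^2d\mu_N$. The portmanteau theorem finishes the proof.
\end{proof}

\end{document}
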